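\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}

\title[Reducts and the Hrushovski property]{Reducts of homogeneous structures\\ with the Hrushovski property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\R}{\mathcal R}
\renewcommand{\S}{\mathcal S}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\begin{abstract}
Thomas conjectured that a structure which is homogeneous in a finite relational language has only finitely many reducts up to first-order interdefinability. We prove this for all such structures which have no algebraicity, geometric elimination of imaginaries and a Ramsey expansion, and which have either the Hrushovski property (EPPA) or the finite submodel property. We also prove it for all strong amalgamation classes with bounded obstacles, and in particular for the Cherlin--Shelah--Shi structures given by finitely many forbidden homomorphisms. The arity of the language is arbitrary, and constants may be added. The reason is uniform: in arity $k$, the orbits of every closed supergroup of the automorphism group are generated by its canonical functions over $k$ constants. As a consequence, first-order definability between reducts is decidable whenever the Ramsey expansion is finitely bounded. The proof confines the effect of a function to the tuples through $k+1$ given points, and then counts types.
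\end{abstract}

\maketitle

\section{Counting reducts without classifying them}

A countable relational structure is \emph{homogeneous} if all isomorphisms between its finite substructures are restrictions of automorphisms. A \emph{reduct} of a structure $\Gamma$ is a structure on the same domain whose relations have first-order definitions in $\Gamma$. Two reducts are identified if they are first-order interdefinable. When $\Gamma$ is $\omega$-categorical, and in particular when it is homogeneous in a finite relational language, its reducts correspond bijectively to the closed permutation groups containing $\Aut(\Gamma)$; see~\cite{Hodges}. Thomas~\cite{Thomas91} conjectured that for a homogeneous structure in a finite relational language there are only finitely many of them. A recent account is given in~\cite{Cameron26}.

Most of the evidence for the conjecture consists of explicit lists. Such lists are known for the order of the rationals~\cite{Cameron76}, also with a constant~\cite{JZ}, for the random graph and the random hypergraphs~\cite{Thomas91,Thomas96}, for the random ordered graph~\cite{BPP}, and for the Henson digraphs~\cite{AK}. Pach, Pinsker, Pluh\'ar, Pongr\'acz and Szab\'o~\cite{PPPPS} showed that the random partial order has five reducts. They also report that the list for the random graph with a single constant was abandoned after 300 entries. The conjecture has moreover been confirmed for whole classes of structures without the independence property. These include the primitive NIP structures of rank one~\cite{Simon} and several classes of slow orbit growth~\cite{BB,Bodor}, and the proofs there rest on a classification of the structures in question. A linear counterpart of the conjecture, the finite length of permutation modules, was recently proved for free amalgamation classes in binary languages~\cite{YBK}.

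The tool of~\cite{PPPPS} is the method of canonical functions from~\cite{BP,BPT}. Given a permutation which violates a relation, one names the elements of a violating tuple by constants. Ramsey theory then replaces the permutation by a function which behaves regularly over these constants. For a fixed number of constants there are only finitely many behaviours. The number of constants needed, however, is not bounded in advance, and in~\cite{PPPPS} it is brought under control by a case analysis specific to partial orders.

In the present paper we bound the number of constants by the arity of the language, under hypotheses which are standard in the theory of homogeneous structures. The main one is the \emph{Hrushovski property}, also known as EPPA, for which the finite submodel property may be substituted. Thomas' conjecture for these structures follows, with no need to know the structure or its reducts explicitly. We also obtain for them a positive answer to the question of Bodirsky, Pinsker and Tsankov~\cite{BPT} whether first-order definability between reducts is decidable.

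Our argument has two halves. Suppose that a closed group does something which is not explained by its canonical functions over few constants. We first move a highly symmetric finite configuration, one point at a time, from a place where nothing unexplained happens to a place where something does. Looking at the first step which goes wrong, we find a function whose unexplained effect is confined to the tuples through a single point. Repeating this, we confine the effect to the tuples through $k+1$ points. Such a function can be applied independently at so many places that it produces more types than a language of arity $k$ can hold.

Some of these ingredients have a history. Thomas~\cite{Thomas96} already passes through finite models of extension axioms one vertex at a time; he obtains these models for the random hypergraphs by a probabilistic argument. That weak elimination of imaginaries lets one connect tuples by changing one entry at a time is a form of a well-known lemma on stabilizers, see for example~\cite{JT}. Counting types is the usual way of showing that a structure is not homogeneous in a finite language.

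We do not settle the conjecture in general. Our hypotheses exclude definable orders, and so they exclude the random partial order itself. They also exclude definable equivalence relations with infinitely many infinite classes.

\section{The results}

Throughout, $\Gamma$ is a structure on a countably infinite domain $D$ which is homogeneous in a finite relational language, and $k\geq 2$ is a bound on the arities of its relations. For $K\subseteq D$ we write $\Aut(\Gamma)_K$ for the pointwise stabilizer of $K$. Functions are applied to tuples entrywise. The closure of a permutation group $\G$ in $D^D$ is denoted by $\overline{\G}$. It is a monoid of injective functions, each of which maps every finite tuple into its own $\G$-orbit.

\subsection{The group formulation}

Recall that $\Gamma$ has \emph{no algebraicity} iff for all finite $K\subseteq D$, the orbits of $\Aut(\Gamma)_K$ on $D\setminus K$ are infinite. A \emph{Ramsey expansion} of $\Gamma$ is an $\omega$-categorical expansion $\Delta$ whose automorphism group is extremely amenable. By~\cite{KPT}, any ordered homogeneous expansion in a finite relational language whose age is a Ramsey class is an example.

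The following definition isolates what our proof uses. Familiar sufficient conditions are given in the next subsection.

\begin{defn}\label{defn:tame}
We call $\Gamma$ \emph{tame} iff it has no algebraicity and satisfies the following two conditions.
\begin{itemize}
\item[(C)] (\emph{Connectivity}.) Let $K\subseteq D$ be finite, and let $b$ be a tuple of distinct elements of $D\setminus K$. Call two tuples in the $\Aut(\Gamma)_K$-orbit of $b$ adjacent iff they differ in exactly one entry. Then the resulting graph has finitely many components.
\item[(F)] (\emph{Finite closure}.) For all $n\geq 1$ and all finite $A\subseteq D$ there is a finite set $T$ with $A^n\subseteq T\subseteq D^n$ and the following property. Whenever $s\in A^n$ and $t\in T$ lie in the same orbit of $\Aut(\Gamma)$, there is $\alpha\in\Aut(\Gamma)$ with $\alpha(s)=t$ and $\alpha[A]^n\subseteq T$.
\end{itemize}
\end{defn}

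A function $f\colon D\to D$ is \emph{canonical} from a structure $\Delta'$ to a structure $\Gamma'$, both with domain $D$, iff it sends any two finite tuples in the same orbit of $\Aut(\Delta')$ to tuples in the same orbit of $\Aut(\Gamma')$. For a finite tuple $e$, possibly empty, $(\Gamma,e)$ is the expansion of $\Gamma$ by constants for the entries of $e$.

\begin{theorem}\label{thm:groups}
Let $\Gamma$ be tame with a Ramsey expansion $\Delta$, and let $e$ be a finite tuple in $D$. For a closed group $\G\supseteq\Aut(\Gamma,e)$, let $\C(\G)$ be the set of those functions in $\overline{\G}$ which are canonical from $(\Delta,e,c)$ to $(\Gamma,e)$ for some $c\in D^k$.
\begin{enumerate}
\item Two finite tuples $u,v$ lie in the same orbit of $\G$ if and only if there are compositions $m,m'$ of functions in $\C(\G)$ such that $m(u)=m'(v)$.
\item There are at most $2^{\lambda^\delta}$ closed groups containing $\Aut(\Gamma,e)$, where $\lambda$ is the number of orbits of $\Aut(\Gamma,e)$ on $D^k$ and $\delta$ is the number of orbits of $\Aut(\Delta,e)$ on $D^{2k}$.
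\end{enumerate}
\end{theorem}

\subsection{The reduct formulation}

We say that $\Gamma$ has the \emph{Hrushovski property} iff each finite substructure $A$ is contained in a finite substructure $B$ such that all isomorphisms between substructures of $A$ extend to automorphisms of $B$. It has the \emph{finite submodel property} iff each first-order sentence true in $\Gamma$ is true in some finite substructure. It has \emph{geometric elimination of imaginaries} iff each open subgroup of $\Aut(\Gamma)$ is commensurable with $\Aut(\Gamma)_E$ for some finite $E\subseteq D$; this is implied by weak elimination of imaginaries.

There is also a purely combinatorial hypothesis. It is a uniform version of the local finiteness of Hubi\v cka and Ne\v set\v ril~\cite{HN}.

\begin{defn}
A \emph{diagram} consists of a finite set $V$ and finitely many injections $\varphi_i\colon V_i\to D$, where $V_i\subseteq V$. A \emph{solution} is an injection $\varphi\colon V\to D$ such that for each $i$ there is $\alpha_i\in\Aut(\Gamma)$ with $\varphi|_{V_i}=\alpha_i\circ\varphi_i$. The \emph{restriction} of the diagram to $U\subseteq V$ consists of $U$ and the maps $\varphi_i|_{V_i\cap U}$. We say that $\Gamma$ has \emph{bounded obstacles} iff there is $m\geq k$ such that a diagram has a solution whenever its restrictions to all sets of size at most $m$ do.
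\end{defn}

\begin{theorem}\label{thm:reducts}
Let $\Gamma$ be homogeneous in a finite relational language and without algebraicity. Assume one of the following.
\begin{enumerate}
\item $\Gamma$ has geometric elimination of imaginaries, a Ramsey expansion, and the Hrushovski property.
\item $\Gamma$ has geometric elimination of imaginaries, a Ramsey expansion, and the finite submodel property.
\item $\Gamma$ has bounded obstacles.
\end{enumerate}
Then $\Gamma$, as well as every expansion of $\Gamma$ by finitely many constants, has only finitely many reducts up to first-order interdefinability.
\end{theorem}

The limits of free amalgamation classes satisfy~(1), by~\cite{Conant,NR,SS}. The random tournament satisfies~(3). So does the homogeneous metric space with distances in $\{0,1,\ldots,d\}$, whose obstacles are the non-metric cycles.

A large supply of examples of arbitrary arity, in general without free amalgamation, comes from forbidden homomorphisms. Let $\F$ be a finite set of finite connected structures in a finite relational language, each having at least one related tuple. Call a structure \emph{$\F$-free} iff no member of $\F$ maps homomorphically into it. By a theorem of Cherlin, Shelah and Shi~\cite{CSS} (see also~\cite[Section~4.3]{Bodirsky}), there is a countable $\omega$-categorical model-complete structure $\Gamma_\F$ without algebraicity whose age is the class of finite $\F$-free structures.

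\begin{cor}\label{cor:css}
For every such $\F$, the structure $\Gamma_\F$ and its expansions by finitely many constants have finitely many reducts up to first-order interdefinability.
\end{cor}

For the last statement, recall that a structure is \emph{finitely bounded} iff its age is given by finitely many forbidden induced substructures.

\begin{cor}\label{cor:decide}
Let $\Gamma$ satisfy (1) or (2) of Theorem~\ref{thm:reducts} with a Ramsey expansion that is homogeneous in a finite relational language and finitely bounded, or let $\Gamma$ satisfy (3); in each case assume it has no algebraicity. Then there is an algorithm which, given relations $R_0,R_1,\ldots,R_r$ defined in $\Gamma$ by quantifier-free formulas, decides whether $R_0$ is first-order definable in $(D;R_1,\ldots,R_r)$.
\end{cor}

\section{Arrays, obstacles, and tameness}

In this section $\Gamma$ is assumed to have no algebraicity. We show that each hypothesis of Theorem~\ref{thm:reducts} makes $\Gamma$ tame and provides a Ramsey expansion. We write $[L]$ for $\{1,\ldots,L\}$.

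\begin{lem}\label{lem:array}
Let $K\subseteq D$ be finite, let $a_1,\ldots,a_r\in D\setminus K$ be distinct, and let $L\geq 1$. Then there are pairwise distinct elements $x_{i,l}\in D\setminus K$, for $i\in[r]$ and $l\in[L]$, such that for every $p\in[L]^r$ the tuple $(x_{1,p_1},\ldots,x_{r,p_r})$ lies in the $\Aut(\Gamma)_K$-orbit of $(a_1,\ldots,a_r)$.
\end{lem}

\begin{proof}
We proceed by induction on $i$. Suppose that the $x_{j,l}$ with $j<i$ have been chosen outside $K\cup\{a_1,\ldots,a_r\}$, and that all tuples $(x_{1,p_1},\ldots,x_{i-1,p_{i-1}},a_i,\ldots,a_r)$ lie in the required orbit. Let $K'$ consist of $K$, these $x_{j,l}$, and $a_{i+1},\ldots,a_r$. The orbit of $a_i$ under $\Aut(\Gamma)_{K'}$ is infinite, and any $L$ new elements of it serve as $x_{i,1},\ldots,x_{i,L}$.
\end{proof}

Call $\varphi\colon V\to D$ a \emph{weak solution} of a diagram iff it satisfies the definition of a solution except possibly for injectivity. It is then still injective on each $V_i$.

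\begin{lem}\label{lem:weak}
A diagram with a weak solution has a solution.
\end{lem}

\begin{proof}
Let $a_1,\ldots,a_r$ enumerate the image of a weak solution $\varphi$, and apply Lemma~\ref{lem:array} with $K=\emptyset$ and $L=|V|$. Send the elements of $\varphi\inv(a_j)$ injectively into $\{x_{j,1},\ldots,x_{j,L}\}$. Each $V_i$ meets each fibre of $\varphi$ at most once, so this map is a solution.
\end{proof}

\begin{prop}\label{prop:standard}
Geometric elimination of imaginaries implies (C). The Hrushovski property implies (F), and so does the finite submodel property.
\end{prop}

\begin{proof}
Let $K$ and $b=(b_1,\ldots,b_r)$ be as in (C). The group $\Aut(\Gamma)_K$ permutes the components transitively. Let $U$ be the stabilizer of the component of $b$; we have to show that $U$ has finite index in $\Aut(\Gamma)_K$.

Set $K_i:=K\cup\{b_j: j\neq i\}$. An automorphism fixing $K_i$ pointwise sends $b$ to itself or to a neighbour, so $U$ contains $\Aut(\Gamma)_{K_i}$. In particular $U$ is open, and hence commensurable with $\Aut(\Gamma)_E$ for a finite $E$. The elements of $E$ have finite orbits under $U$, and therefore under each $\Aut(\Gamma)_{K_i}$. As there is no algebraicity, $E\subseteq\bigcap_i K_i=K$. Thus $U\subseteq\Aut(\Gamma)_K\subseteq\Aut(\Gamma)_E$, and the index is finite.

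Now let $A$ and $n$ be as in (F). If $B\supseteq A$ witnesses the Hrushovski property, set $T:=\{\sigma(u):\sigma\in\Aut(B),\ u\in A^n\}$. Let $s\in A^n$ and $t=\sigma(u)\in T$ lie in the same orbit. Then $s\mapsto u$ is an isomorphism between substructures of $A$, and so it extends to some $\tau\in\Aut(B)$. Any automorphism of $\Gamma$ extending $\sigma\tau$ is as required.

Finally, consider the sentence stating that there is a copy of $A$, and that for each $s\in A^n$, every tuple with the quantifier-free type of $s$ is the image of $s$ under an embedding of $A$. By homogeneity it holds in $\Gamma$. If it holds in a finite substructure $B$, then we may assume $A\subseteq B$, and $T:=B^n$ is as required.
\end{proof}

For bounded obstacles we need two known theorems. The first is due to Herwig and Lascar.

\begin{fact}[{\cite[Theorem~3.2]{HL}}]\label{fact:HL}
Let $\OO$ be a finite set of finite structures in a finite relational language. Let $A$ be a finite substructure of an $\OO$-free structure to whose automorphisms all partial automorphisms of $A$ extend. Then $A$ is a substructure of a finite $\OO$-free structure with the same extension property.
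\end{fact}

A structure is \emph{irreducible} iff any two distinct elements occur together in a related tuple. A \emph{completion} of a structure $C$ in a class of irreducible structures is a homomorphism from $C$ to a member of the class which is an embedding on every irreducible substructure of $C$. The class $\R$ of all finite linearly ordered structures in a given finite relational language is a Ramsey class~\cite{NR}. Hence the following is a special case of the theorem of Hubi\v cka and Ne\v set\v ril on locally finite subclasses.

\begin{fact}[\cite{HN}]\label{fact:HN}
Let $\K\subseteq\R$ be a hereditary class with strong amalgamation. Suppose there is $m$ such that a finite structure has a completion in $\K$ whenever it has a completion in $\R$ and all its substructures of size at most $m$ have completions in $\K$. Then $\K$ is a Ramsey class.
\end{fact}

\begin{prop}\label{prop:obstacles}
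If $\Gamma$ has bounded obstacles, then it is tame, and its expansion by a generic linear order is a finitely bounded Ramsey expansion.
\end{prop}

\begin{proof}
Let $m$ be as in the definition of bounded obstacles.

\textbf{Step 1: Connectivity.}
We show that the graph in (C) is connected. Let $b=(b_1,\ldots,b_r)$ and $b'$ lie in the same orbit of $\Aut(\Gamma)_K$. By Lemma~\ref{lem:array} the orbit contains a tuple disjoint from both, so we may assume that $b$ and $b'$ are disjoint.

Set $N:=m+3$ and $V:=K\cup\{y_1,\ldots,y_{Nr}\}$. Here $(y_1,\ldots,y_r)=b$, the last $r$ of the $y_j$ form the tuple $b'$, and the others are new symbols. A \emph{window} is a set $K\cup\{y_{i+1},\ldots,y_{i+r}\}$. Consider the diagram on $V$ with the following maps:
\begin{itemize}
\item the identity on $K\cup b\cup b'$;
\item for each window, the map which fixes $K$ and sends $y_j$ to $b_{j'}$, where $j'\equiv j \pmod r$.
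\end{itemize}

A set $U\subseteq V$ of size at most $m$ misses one of the $N-2$ inner blocks $\{y_{sr+1},\ldots,y_{sr+r}\}$, where $1\leq s\leq N-2$. Start with the identity on $K\cup b\cup b'$. Extend it to $y_{r+1},\ldots,y_{sr}$ from left to right, and to the elements beyond the missed block from right to left. At each step exactly one new window is completed, and since there is no algebraicity, it can be given the required type using a new element of $D$. Any window meeting the missed block has its remaining elements inside a completed window, with which its map agrees. Hence the restriction to $U$ has a solution.

Therefore the whole diagram has a solution, which we may take to be the identity on $K\cup b\cup b'$. The images of the consecutive windows, with their entries arranged by residues modulo $r$, form a path from $b$ to $b'$.

\textbf{Step 2: Finite closure.}
Let $\Gamma'$ be the structure on $D$ with one relation for each orbit of injective tuples of length at most $k$. Let $\OO$ be the set of structures in its language which have at most $m$ elements and no homomorphism to $\Gamma'$. Given a finite $A\subseteq D$, viewed as a substructure of $\Gamma'$, let $B\supseteq A$ be provided by Fact~\ref{fact:HL}.

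The related tuples of $B$ form a diagram, each tuple being mapped to a representative of the orbit named by its relation. As $B$ is $\OO$-free, the restrictions to sets of size at most $m$ have weak solutions, and hence solutions by Lemma~\ref{lem:weak}. So there is an injective homomorphism $\varphi\colon B\to\Gamma'$.

By homogeneity, every injective homomorphism from $A$ to $\Gamma'$ extends to an automorphism of $\Gamma$. Hence we may assume that $\varphi$ is the identity on $A$. Set
\[
T:=\{\varphi(\sigma(u)):\sigma\in\Aut(B),\ u\in A^n\}.
\]
If $s\in A^n$ lies in the orbit of $\varphi(\sigma(u))$, then it lies in the orbit of $u$, and so $\tau(s)=u$ for some $\tau\in\Aut(B)$. An automorphism of $\Gamma$ extending $\varphi\sigma\tau|_A$ is as required in (F).

\textbf{Step 3: The Ramsey expansion.}
Let $\K$ be the class of all linearly ordered members of the age of $\Gamma$. It has strong amalgamation because $\Gamma$ has no algebraicity, and its Fra\"iss\'e limit $\Delta$ can be taken to be an expansion of $\Gamma$.

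Let $C$ satisfy the two conditions in Fact~\ref{fact:HN}. Since $C$ has a completion in $\R$, its order relation extends to a linear order $\prec$, and its irreducible substructures are linearly ordered. Its irreducible substructures of size at most $k$ belong to $\K$. Their embeddings into $\Gamma$, ignoring the order, form a diagram on $C$. The restrictions of this diagram to sets of size at most $m$ have weak solutions, and so the diagram has a solution $\varphi$. Then $\varphi$ is a completion of $C$ in $\K$, where $\varphi[C]$ carries the structure induced by $\Gamma$ and the image of $\prec$. Thus $\K$ is a Ramsey class.

Finally, if all substructures of size at most $m$ of a finite structure embed into $\Gamma$, then their embeddings form a diagram, and a solution of it is an embedding of the whole structure. So $\Gamma$ and $\Delta$ are finitely bounded.
\end{proof}

\section{Ramsey theory: canonical functions over $k$ constants}

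In this section and the next, $\Gamma$ is tame, $\Delta$ is a Ramsey expansion of $\Gamma$, and $e$ is a finite tuple. We write $E$ for the set of entries of $e$, and set $\HH:=\Aut(\Gamma,e)$. Ramsey theory enters only through the following result from~\cite{BPT}; a short proof is given in~\cite{BPcan}.

\begin{fact}\label{fact:canonical}
Let $f\colon D\to D$, and let $c$ be a finite tuple in $D$. Then the closure of the set
\[
\{\alpha\circ f\circ\beta:\alpha\in\HH,\ \beta\in\Aut(\Delta,e,c)\}
\]
contains a function which is canonical from $(\Delta,e,c)$ to $(\Gamma,e)$.
\end{fact}

\begin{lem}\label{lem:finite}
As $\G$ ranges over the closed groups containing $\HH$, the set $\C(\G)$ takes at most $2^{\lambda^\delta}$ values.
\end{lem}

\begin{proof}
Let $c^1,\ldots,c^r$ represent the orbits of $\Aut(\Delta,e)$ on $D^k$. If $f$ is canonical from $(\Delta,e,\beta(c^i))$ to $(\Gamma,e)$, where $\beta\in\Aut(\Delta,e)$, then $f\circ\beta$ is canonical from $(\Delta,e,c^i)$ to $(\Gamma,e)$. Moreover, $f\in\overline{\G}$ if and only if $f\circ\beta\in\overline{\G}$. So it suffices to consider the tuples $c^i$.

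A canonical function from $(\Delta,e,c^i)$ to $(\Gamma,e)$ induces a map from the orbits of $\Aut(\Delta,e,c^i)$ on $D^k$ to the orbits of $\HH$ on $D^k$. We call this map its \emph{behaviour}. By the homogeneity of $\Gamma$, the $\HH$-orbit of a tuple is determined by the $\HH$-orbits of the $k$-tuples formed from its entries. Hence two functions with the same behaviour send each finite tuple into the same $\HH$-orbit, and one of them belongs to $\overline{\G}$ if and only if the other does.

Thus $\C(\G)$ is determined by a set of behaviours. If $\Aut(\Delta,e,c^i)$ has $\delta_i$ orbits on $D^k$, then $\sum_i\delta_i=\delta$. Since $\lambda\geq 2$, the number of behaviours is at most $\sum_i\lambda^{\delta_i}\leq\lambda^\delta$.
\end{proof}

We will also need a standard compactness argument.

\begin{lem}\label{lem:limit}
Let $\G\supseteq\HH$ be a closed group, and let $f_1,f_2,\ldots\in\overline{\G}$. Then there is $f\in\overline{\G}$ such that for every finite tuple $u$, the tuples $f(u)$ and $f_i(u)$ lie in the same $\HH$-orbit for infinitely many $i$.
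\end{lem}

\begin{proof}
Enumerate $D$ as $d_1,d_2,\ldots$. The group $\HH$ has finitely many orbits on each $D^j$. Passing to a subsequence, we may thus assume that the $\HH$-orbit of $f_i(d_1,\ldots,d_j)$ is the same for all $i\geq j$. Choose $\alpha_i\in\HH$ successively so that $\alpha_{i+1}f_{i+1}$ agrees with $\alpha_if_i$ on $d_1,\ldots,d_i$, and let $f$ be the limit of the $\alpha_if_i$.
\end{proof}

\section{Localizing and counting}

\subsection{Confining a set of tuples to a point}

The following proposition is the only place where (C) and (F) are used. Informally, it says that a non-empty set of tuples which can be avoided altogether can also be met in such a way that all tuples which meet it pass through one point.

\begin{prop}\label{prop:localize}
Let $K\subseteq D$ be finite, and let $\B\subseteq D^n$ be non-empty. Suppose that for every finite $F\subseteq D$ there is $\beta\in\Aut(\Gamma)_K$ with $\beta[F]^n\cap\B=\emptyset$. Then there are a tuple $s\in D^n$ and an entry $a\notin K$ of $s$ such that for every finite $A\subseteq D$ there is $\alpha\in\Aut(\Gamma)_K$ with the following properties:
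\begin{itemize}
\item $\alpha(s)\in\B$;
\item $\alpha(u)\notin\B$ for all $u\in A^n$ which do not have $a$ as an entry.
\end{itemize}
\end{prop}

\begin{proof}
Fix a finite set $S$ of representatives of the orbits of $\Aut(\Gamma)_K$ on $D^n$, at least one of which belongs to $\B$. We will find $s\in S$, $a$ and $\alpha$ for each finite $A$ with $K\subseteq A$ and $S\subseteq A^n$. This suffices: there are finitely many possibilities for $(s,a)$, so one of them works for infinitely many members of an increasing sequence of sets $A$ exhausting $D$, and hence for all finite $A$.

\textbf{Step 1: A finite closed family over $K$.}
Let $z$ enumerate $K$. Apply (F) to $A$ and $n+|K|$, obtaining a set $T'$, and put $T:=\{t\in D^n:(z,t)\in T'\}$. Then $T$ is finite and contains $A^n$. Moreover:
\begin{itemize}
\item[($*$)] if $s\in A^n$ and $t\in T$ lie in the same orbit of $\Aut(\Gamma)_K$, then there is $\gamma\in\Aut(\Gamma)_K$ with $\gamma(s)=t$ and $\gamma[A]^n\subseteq T$.
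\end{itemize}
Indeed, (F) gives an automorphism $\gamma$ which sends $(z,s)$ to $(z,t)$, and which sends $(z,u)$ into $T'$ for all $u\in A^n$.

\textbf{Step 2: Every component contains a clean tuple.}
Let $b$ enumerate those elements of $D\setminus K$ which occur in tuples of $T$, and consider the graph of (C) on the orbit of $b$. For a vertex $b'$, let $\varphi_{b'}$ be the map which fixes $K$ pointwise and sends $b$ to $b'$. Call $b'$ \emph{clean} iff $\varphi_{b'}(t)\notin\B$ for all $t\in T$.

Pick one vertex from each of the finitely many components. Let $F$ consist of $K$ and the entries of these vertices, and let $\beta$ be as in the hypothesis. The images under $\beta$ of the chosen vertices are clean. Since $\beta$ permutes the components, every component contains a clean vertex.

\textbf{Step 3: The first step which goes wrong.}
The vertex $b$ is not clean, because $S\subseteq T$. Hence its component contains adjacent vertices $b',b''$ such that $b'$ is clean and $b''$ is not. The maps $\varphi_{b'}$ and $\varphi_{b''}$ differ at exactly one element $x\notin K$. So $\varphi_{b''}(t')\notin\B$ for all $t'\in T$ which do not have $x$ as an entry, while $\varphi_{b''}(t)\in\B$ for some $t\in T$. In particular, $x$ is an entry of $t$.

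Let $s\in S$ represent the orbit of $t$, and let $\gamma$ be as in $(*)$. Set $a:=\gamma\inv(x)$, which is an entry of $s$ outside $K$. Let $\gamma'\in\Aut(\Gamma)_K$ extend $\varphi_{b''}$, and put $\alpha:=\gamma'\circ\gamma$. Then $\alpha(s)=\varphi_{b''}(t)\in\B$. If $u\in A^n$ does not have $a$ as an entry, then $\gamma(u)$ belongs to $T$ and does not have $x$ as an entry. Therefore $\alpha(u)\notin\B$.
\end{proof}

\subsection{Terminal tuples}

Fix a closed group $\G\supseteq\HH$ and $n\geq 1$. Let $\M$ be the monoid of all compositions of functions in $\C(\G)$. Since the elements of $\HH$ are canonical, we have $\HH\subseteq\M\subseteq\overline{\G}$.

The functions in $\M$ need not be invertible within $\M$, and the next definition serves to get around this.

\begin{defn}
For $u,v\in D^n$, write $u\to v$ iff $v=m(u)$ for some $m\in\M$. This is a quasiorder, and $[u]$ denotes the class of $u$ under the associated equivalence relation. We call $u$, and also its class, \emph{terminal} iff $u\to v$ implies $v\to u$ for all $v$. We write $\S(u)$ for the set of terminal classes $[v]$ with $u\to v$.

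A function $f\in\overline{\G}$ \emph{diverts} $u\in D^n$ iff $u$ is terminal and $\S(f(u))\neq\{[u]\}$.
\end{defn}

The classes are unions of $\HH$-orbits, so there are finitely many, and $\S(u)$ is never empty. We will use the following immediate observations.
\begin{itemize}
\item For $m\in\M$ we have $\S(m(u))\subseteq\S(u)$.
\item A function in $\M$ maps each terminal tuple into its own class. In particular, it diverts no tuple.
\item Whether $f$ diverts $u$ depends only on the $\HH$-orbits of $u$ and $f(u)$. In particular, for $\alpha,\beta\in\HH$, the function $\alpha f\beta$ diverts $u$ if and only if $f$ diverts $\beta(u)$.
\end{itemize}

\begin{lem}\label{lem:avoid}
Let $f\in\overline{\G}$, let $J\subseteq D$ have at most $k$ elements, and let $F\subseteq D$ be finite. Then there is $\beta\in\Aut(\Gamma)_{E\cup J}$ such that $f$ diverts no tuple in $\beta[F]^n$.
\end{lem}

\begin{proof}
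Pick $c\in D^k$ having all elements of $J$ among its entries, and let $g$ be the canonical function provided by Fact~\ref{fact:canonical}. Then $g\in\C(\G)$, and so $g$ diverts no tuple. On $F$, it agrees with $\alpha f\beta$ for some $\alpha\in\HH$ and some $\beta\in\Aut(\Delta,e,c)\subseteq\Aut(\Gamma)_{E\cup J}$. This $\beta$ is as required.
\end{proof}

\subsection{Climbing to $k+1$ points}

\begin{lem}\label{lem:climb}
Suppose that some function in $\overline{\G}$ diverts some tuple in $D^n$. Then for each $j\leq k+1$ there are $f\in\overline{\G}$ and a $j$-element set $J\subseteq D\setminus E$ such that $f$ diverts some tuple, and such that every tuple diverted by $f$ has all elements of $J$ among its entries.
\end{lem}

\begin{proof}
For $j=0$ this is the hypothesis. Suppose we have $f$ and $J$ for some $j\leq k$. Let $\B$ be the set of tuples diverted by $f$, and set $K:=E\cup J$. By Lemma~\ref{lem:avoid}, Proposition~\ref{prop:localize} applies; let $s$ and $a$ be as it provides. Let $A_1\subseteq A_2\subseteq\cdots$ be finite sets exhausting $D$, with corresponding automorphisms $\alpha_i\in\Aut(\Gamma)_K$.

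Each $f\alpha_i$ diverts $s$. Suppose it diverts $u\in A_i^n$. Then $\alpha_i(u)\in\B$, and so $a$ is an entry of $u$. Moreover, $\alpha_i(u)$ has all elements of $J$ among its entries, and since $\alpha_i$ fixes $J$ pointwise, the same holds for $u$.

Let $f'\in\overline{\G}$ be obtained from the sequence $(f\alpha_i)$ by Lemma~\ref{lem:limit}. Then $f'$ diverts $s$. Any tuple diverted by $f'$ is diverted by $f\alpha_i$ for infinitely many $i$, and so has all elements of $J\cup\{a\}$ among its entries.
\end{proof}

\subsection{Too many types}

\begin{prop}\label{prop:nodivert}
No function in $\overline{\G}$ diverts any tuple in $D^n$.
\end{prop}

\begin{proof}
Suppose otherwise. Let $f$ and $J=\{a_1,\ldots,a_{k+1}\}$ be as in Lemma~\ref{lem:climb}, and let $s$ be a tuple diverted by $f$.

Let $L\geq 1$. Apply Lemma~\ref{lem:array} to $a_1,\ldots,a_{k+1}$, with $K$ consisting of $E$ and the entries of $s$ outside $J$. For $p\in[L]^{k+1}$, let $s_p$ be the tuple obtained from $s$ by replacing each $a_i$ by $x_{i,p_i}$. Every $s_p$ lies in the $\HH$-orbit of $s$. The set $Y$ of all entries of the tuples $s_p$ has at most $n+(k+1)L$ elements.

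We claim that for every $P\subseteq[L]^{k+1}$ there is $h_P\in\overline{\G}$ such that all tuples $h_P(s_q)$ are terminal, and
\[
h_P(s_q)\in[s]\quad\text{if and only if}\quad q\notin P.
\]
For $P=\emptyset$ take the identity. Suppose that $h_P$ is given and $p\notin P$. Since $h_P(s_p)\in[s]$, there is $m\in\M$ with $mh_P(s_p)=s$. Write $v_q:=mh_P(s_q)$. Each $v_q$ is terminal and belongs to the class of $h_P(s_q)$.

Let $q\neq p$, say $q_i\neq p_i$. Then $x_{i,p_i}$ is not an entry of $s_q$. The injection $mh_P$ sends $x_{i,p_i}$ to $a_i$, so $a_i$ is not an entry of $v_q$. Hence $f$ does not divert $v_q$, that is,
\[
\S(f(v_q))=\{[v_q]\}\quad\text{for all } q\neq p.
\]
On the other hand, $f$ does divert $v_p=s$. So there is $m_1\in\M$ such that $m_1f(v_p)$ is terminal and does not belong to $[s]$.

Now treat the indices $q\neq p$ one after the other, each time composing with a function in $\M$ which makes the current image of $v_q$ terminal. Tuples which are already terminal stay in their classes. Each $v_q$ with $q\neq p$ ends up in $[v_q]$, as this is the only terminal class that can be reached from $f(v_q)$. The resulting composition serves as $h_{P\cup\{p\}}$, and the claim follows.

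Let $y$ enumerate $Y$. Since $[s]$ is a union of $\HH$-orbits, the tuples $h_P(y)$ lie in pairwise distinct $\HH$-orbits. There are $2^{L^{k+1}}$ of them. But by homogeneity, the $\HH$-orbit of a tuple $w$ is determined by the atomic formulas satisfied by $(e,w)$. Hence there is a constant $C$, independent of $L$, such that
\[
2^{L^{k+1}}\leq 2^{C\,(|E|+n+(k+1)L)^k}.
\]
For large $L$ this is false.
\end{proof}

\subsection{Proofs of the results}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
If $m(u)=m'(v)$ with $m,m'\in\M\subseteq\overline{\G}$, then $u$ and $v$ lie in the same $\G$-orbit. Conversely, let $u,v\in D^n$ lie in the same $\G$-orbit, and pick terminal tuples $u',v'$ with $u\to u'$ and $v\to v'$. These lie in the same $\G$-orbit as well, say $g(u')=v'$ with $g\in\G$. By Proposition~\ref{prop:nodivert}, $g$ does not divert $u'$, and so $[v']=[u']$. Thus $u\to v'$ and $v\to v'$, which proves~(1).

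A closed group is determined by its orbits on finite tuples. By~(1), the group $\G$ is therefore determined by $\C(\G)$, and (2) follows from Lemma~\ref{lem:finite}.
\end{proof}

Theorem~\ref{thm:reducts} is now a consequence of Theorem~\ref{thm:groups} and Propositions~\ref{prop:standard} and~\ref{prop:obstacles}.

\begin{proof}[Proof of Corollary~\ref{cor:css}]
As $\Gamma_\F$ is $\omega$-categorical and model-complete, every finite tuple $u$ is contained in a finite substructure $W$ such that all embeddings of $W$ into $\Gamma_\F$ preserve the type of $u$. Call such a $W$ a \emph{witness} for $u$. Let $k\geq 2$ bound the arities of the language and the sizes of the members of $\F$.

We first recall why $\Gamma_\F$ is interdefinable with a homogeneous structure of arity $k$; this is known, see~\cite[Section~4.3]{Bodirsky}. Let $u,u'$ be injective tuples whose corresponding subtuples of length at most $k$ have the same types. Glue disjoint copies of witnesses $W,W'$ along $u=u'$, adding no further related tuples. Suppose a member of $\F$ maps homomorphically into the result. Its image meets $u$ in at most $k$ elements, so the part of the homomorphism going into $W'$ can be moved by an automorphism of $\Gamma_\F$ so as to fit the part going into $W$. This yields a homomorphism into $\Gamma_\F$, which is absurd. So the glued structure embeds into $\Gamma_\F$, and the image of $u=u'$ has both the type of $u$ and that of $u'$. Hence the structure $\Gamma$ whose relations are the orbits of $\Gamma_\F$ on $k$-tuples is homogeneous and interdefinable with $\Gamma_\F$.

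It remains to check that $\Gamma$ has bounded obstacles. Let $r\geq 2$ bound the number of related tuples in a member of $\F$, and set $m:=kr$. Consider a diagram whose restrictions to sets of size at most $m$ have solutions. By homogeneity we may replace each $\varphi_i$ by its restrictions to sets of size at most $k$, and so assume $|V_i|\leq k$. Let $W_i$ be a witness for $\varphi_i[V_i]$, and let $C$ be obtained by gluing disjoint copies of the $W_i$ to $V$ along the maps $\varphi_i$.

Take any $r$ of the pieces $W_i$. A solution on the union of the corresponding sets $V_i$ extends to a map from the union of these pieces to $\Gamma_\F$ which is an embedding on each of them. Applied to two pieces, this shows that each $W_i$ is an induced substructure of $C$. Applied to $r$ pieces, it shows that $C$ is $\F$-free. Hence $C$ embeds into $\Gamma_\F$, and the restriction of an embedding to $V$ is a solution. Now Theorem~\ref{thm:reducts}~(3) applies.
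\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:decide}]
By Propositions~\ref{prop:standard} and~\ref{prop:obstacles}, $\Gamma$ is tame and has a finitely bounded homogeneous Ramsey expansion $\Delta$. For each of the finitely many closed groups $\G\supseteq\Aut(\Gamma)$, the algorithm stores the finite set of behaviours which describes $\C(\G)$ in the proof of Lemma~\ref{lem:finite}.

Given $n$, it lists the orbits of $\Aut(\Delta,c^i)$ on $D^n$, which is possible since $\Delta$ is homogeneous and finitely bounded. For each such orbit and each stored behaviour over $c^i$, it joins the $\Aut(\Gamma)$-orbit containing that orbit to the $\Aut(\Gamma)$-orbit into which the behaviour sends it. By Theorem~\ref{thm:groups}~(1), the components of the resulting finite graph are the orbits of $\G$ on $D^n$. So the algorithm can test whether $\G$ preserves a given relation. Finally, $R_0$ is first-order definable in $(D;R_1,\ldots,R_r)$ if and only if each of the groups $\G$ which preserves $R_1,\ldots,R_r$ also preserves $R_0$.
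\end{proof}

\subsection{The role of order}

The random partial order fails condition (F) already for $n=1$ and a two-element chain $A$, since the finite set $T$ could have no maximal element. The conclusion of Proposition~\ref{prop:localize} fails for it as well. Take $K=\emptyset$, and let $\B$ be the set of elements below a fixed point; this set can be avoided, but anything below an element of $\B$ is again in $\B$. We do not know whether (F) can be omitted from Theorem~\ref{thm:groups}.

\end{document}
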